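\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lev}{\mathfrak{l}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ov}{\overline}
\newcommand{\bil}[2]{\langle #1, #2 \rangle}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\renewcommand{\labelenumi}{(\alph{enumi})}
\allowdisplaybreaks

\title[Faithful braid actions on quantum tensor space]%
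{Faithfulness of the braid group action on quantum tensor space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}\noindent
Let $\g$ be a complex simple Lie algebra, $q$ an indeterminate, and
$V_q(\lambda)$ the finite-dimensional simple $U_q(\g)$-module of highest
weight $\lambda\ne0$. The braid group $B_n$ acts on
$V_q(\lambda)^{\otimes n}$ through the $R$-matrix:
\[
\sigma_r\mapsto 1^{\otimes(r-1)}\otimes\check R\otimes1^{\otimes(n-r-1)}.
\]
We prove that this action is faithful for all $n$, apart from an explicit
list of possible exceptions. These occur only in types $\mathsf A$,
$\mathsf C$ and $\mathsf G_2$, and only for multiples of the highest weight
of a smallest nontrivial representation. In particular, the action is
faithful for the adjoint representation of $\sll_3$, for $\wedge^2\C^4$,
and for every $\lambda\ne 0$ in types $\mathsf B$, $\mathsf D$, $\mathsf E$,
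$\mathsf F$. It follows that doubling the strands embeds $B_n$ in the group
of units of the Iwahori--Hecke algebra $H_{2n}(q)$. The proof locates a
deformation of the tensor square of the Burau representation inside tensor
space, and shows that one sign of the deformation parameter destroys the
Burau kernel.
\end{abstract}
\maketitle

\section{Introduction}\noindent
We work with complex Lie algebras, and number the nodes of Dynkin diagrams
as in \cite{Bou}. In classical Schur--Weyl duality the symmetric group acts
on $V^{\otimes n}$ by permuting the factors, and it does so faithfully as
soon as $\dim V>1$. For a quantized enveloping algebra $U_q(\g)$ its place
is taken by Artin's braid group $B_n$, acting through the $R$-matrix. These
actions underlie quantum Schur--Weyl duality \cite{Jim} and the
Reshetikhin--Turaev link invariants \cite{RT}. The question of their
faithfulness goes back to Jones \cite{Jon}, and it bears on the question of
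whether the invariants detect the unknot \cite{Big02,Ito}. As far as we
know, faithfulness for $n\ge5$ has not been established for any
finite-dimensional module of any simple $\g$.

The layer of tensor space just below the highest weight vector is a sum of
Burau representations. The Burau representation is faithful for $n\le3$ and,
according to the recent preprint \cite{BBB}, for $n=4$. It is unfaithful for
$n\ge5$ \cite{Moo,LP,Big99}. Doty and Giaquinto \cite{DG} decomposed its
tensor powers and found their centralizer algebras, but of course the Burau
kernel acts trivially on all of these. In this paper we study the next layer
of tensor space. It contains deformations of the tensor square of the Burau
representation, governed by a rational number $c$ which is minus an
eigenvalue of a Casimir operator. Everything depends on the sign of $c$.

Our main result, Theorem \ref{thm:main}, is that $B_n$ acts faithfully on
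$V_q(\lambda)^{\otimes n}$, even modulo scalars, for all $n$ and all
$\lambda\ne0$, with the following possible exceptions: the multiples of
$\omega_1$ and $\omega_\ell$ in type $\mathsf A_\ell$; the weights
$k\omega_1$ in type $\mathsf C_\ell$ for which $(\ell-1)/k$ has even
numerator; and the odd multiples of $\omega_1$ in type $\mathsf G_2$.

Corollary \ref{cor:Hecke} deduces that $B_n$ embeds in the Iwahori--Hecke
algebra $H_{2n}(q)$. Corollary \ref{cor:links} deduces that, outside the
same exceptions, a single Reshetikhin--Turaev invariant of the closure of
an $n$-braid decides whether the braid is trivial.

The closest earlier work is that of Bigelow \cite{Big01} and Krammer
\cite{Kra}, who proved that a two-parameter representation due to Lawrence
\cite{Law} is faithful. That representation occurs in the
Birman--Murakami--Wenzl algebra \cite{Zin}, in tensor powers of a generic
Verma module \cite{JK}, and in the Links--Gould representations \cite{MW}.
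Each of those settings has a second free parameter. For a fixed $\g$ and
$\lambda$ both of Lawrence's parameters are, up to sign, powers of $q$. The
theorems of Bigelow and Krammer do not cover such specializations.

The main technical step is Theorem \ref{thm:key}, on the crossings of an arc
with a line in the punctured plane. Bigelow showed that the extreme terms of
a certain intersection polynomial cannot cancel, when monomials are ordered
lexicographically. We show that the same holds for every weighting of the
exponents by positive numbers. The intersection pairing, and the covering
space argument in Appendix \ref{sec:proof}, are adapted from \cite{Big01}.
The new point is Lemma \ref{lem:descent}, which lowers one exponent without
raising the others. We pass from tensor space to the intersection pairing in
Sections \ref{sec:braid}--\ref{sec:homology}, using the Drinfeld--Kohno
theorem and the integrals of Schechtman and Varchenko \cite{SV}.

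We do not settle the exceptional cases. They include all representations of
$\sll_2$, so the faithfulness of the Jones representation itself remains
open. It would also be interesting to know whether Theorem \ref{thm:main}
survives the specialization of $q$ to some algebraic number.

\section{The braid group action}\label{sec:braid}\noindent
Fix $n\ge2$. The group $B_n$ has generators $\sigma_1,\dots,\sigma_{n-1}$.
It is torsion-free, and the central pure braids are the powers of the full
twist \cite{KT}. We regard $B_n$ as the group of isotopy classes of compactly
supported homeomorphisms of $\C$ preserving
\[
P=\{\ii,2\ii,\dots,n\ii\},\qquad \ii=\sqrt{-1}.
\]
Then $\sigma_r$ is the half twist along the segment $F_r$ from $r\ii$ to
$(r+1)\ii$.

Let $\g$ be a simple Lie algebra with Cartan subalgebra $\h$, simple roots
$\alpha_i$ and fundamental weights $\omega_i$. Let $(-,-)$ be the invariant
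form for which short roots have squared length $2$, and let
$\Omega\in\g\otimes\g$ be the corresponding Casimir tensor. Fix a dominant
integral weight $\lambda\ne0$. Write $V$ for the simple $\g$-module of
highest weight $\lambda$, and $v$ for a highest weight vector.

Let $V_q(\lambda)$ be the corresponding $U_q(\g)$-module of type 1. The
ground field is $\C(q)$ with a suitable root of $q$ adjoined. The braiding
$\check R$ of $V_q(\lambda)\otimes V_q(\lambda)$, applied in places $r$ and
$r+1$, defines a representation
\[
\rho: B_n\to\GL\big(V_q(\lambda)^{\otimes n}\big).
\]

Put $\Theta=\Omega-(\lambda,\lambda)$, an operator on $V\otimes V$. For
$r\ne s$ let $\Theta_{rs}=\Theta_{sr}$ denote its action in places $r,s$ of
$V^{\otimes n}$. For $h\in\C$, the Knizhnik--Zamolodchikov equation
\begin{equation}\label{eq:KZ}
d\Psi=h\sum_{r<s}\Theta_{rs}\Psi\; d\log(z_r-z_s)
\end{equation}
has a monodromy representation $\rho_h$ of the pure braid group on
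$V^{\otimes n}$.

\begin{lem}\label{lem:DK}
If $g$ is a pure braid and $\rho(g)$ is a scalar, then $\rho_h(g)$ is a
scalar for every $h\in\C$.
\end{lem}

\begin{proof}
The Drinfeld--Kohno theorem (\cite{Koh,Dri}; see \cite[Chap.~XIX]{Kas}) says
that, on putting $q=e^{\pi\ii h}$ with $h$ a formal variable, $\rho$ becomes
isomorphic to the monodromy of \eqref{eq:KZ} with $\Omega$ in place of
$\Theta$. The change from $\Omega$ to $\Theta$ multiplies the monodromy by
scalars. So the Taylor series of the entire function $h\mapsto\rho_h(g)$ has
scalar coefficients.
\end{proof}

\section{The top layers of tensor space}\label{sec:layers}\noindent
In this section we find subspaces of $V^{\otimes n}$ on which the operators
$\Theta_{rs}$ depend on only three numbers.

Let $S=\{i:(\lambda,\alpha_i)>0\}$. The \emph{level} of a root is the sum of
its coefficients on the $\alpha_i$ with $i\in S$. This defines a grading
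$\g=\bigoplus_j\g_j$, and $\lev=\g_0$ is a Levi subalgebra. For each positive
root $\beta$ choose root vectors $e_\beta,f_\beta$ of weights $\beta,-\beta$
with $(e_\beta,f_\beta)=1$. If $\{x_\mu\}$, $\{x^\mu\}$ are dual bases of
$\lev$, then
\begin{equation}\label{eq:Omega}
\Omega=\Omega_\lev+\sum_{\beta\text{ of level}>0}
(e_\beta\otimes f_\beta+f_\beta\otimes e_\beta),\qquad
\Omega_\lev=\sum_\mu x_\mu\otimes x^\mu .
\end{equation}
As an $\lev$-module, $\g_{-1}=\bigoplus_{i\in S}U_i$, where $U_i$ is spanned
by the $f_\beta$ such that $\beta$ has level one and involves $\alpha_i$.

Let $t_\lambda\in\h$ correspond to $\lambda$ under the form. Then
$xv=(x,t_\lambda)v$ for all $x\in\lev$. If $f\in U_i$ and
$a=(\lambda,\alpha_i)$ then $[t_\lambda,f]=-af$. Hence
\begin{equation}\label{eq:efv}
efv=[e,f]v=(e,[f,t_\lambda])\,v=a\,(e,f)\,v\qquad(e\in\g_1).
\end{equation}
In particular, the map $f\mapsto fv$ is injective on $\g_{-1}$. From
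\eqref{eq:Omega} and \eqref{eq:efv} we get
\begin{equation}\label{eq:level1}
\Theta(v\otimes v)=0,\qquad
\Theta(fv\otimes v)=a\,(v\otimes fv-fv\otimes v).
\end{equation}

\begin{rmk}\label{rmk:Burau}
Fix $0\ne f\in U_i$. The $n$ tensors having $fv$ in one place and $v$ in the
others span a copy of $\C^n$. By \eqref{eq:level1}, $\Theta_{rs}$ acts on it
as $a((r,s)-1)$, where $(r,s)$ is the transposition. This is the
infinitesimal form of the Burau representation. The operator
$\sum_{r<s}\Theta_{rs}$ has eigenvalues $0$ and $-na$ on this space.
\end{rmk}

\begin{defn}
An \emph{eigentensor} is a nonzero $w\in U_i\otimes U_j$, where $i,j\in S$,
such that $\Omega_\lev w=-cw$ for some number $c$. If $i=j$ we require $w$ to
be symmetric or antisymmetric. We put $\eta=-1$ in the antisymmetric case
and $\eta=1$ in all other cases, and we put
\[
a=(\lambda,\alpha_i),\qquad a'=(\lambda,\alpha_j).
\]
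The eigentensor is \emph{attracting} if $c>0$.
\end{defn}

Fix an eigentensor and write it as $w=\sum f\otimes f'$, suppressing the
index of summation. We define vectors in $V^{\otimes n}$, all of which have
$v$ in the places not mentioned. For $r\ne s$, let $w_{rs}$ be the sum of the
tensors with $fv$ in place $r$ and $f'v$ in place $s$. Let $y_r$ have
$\sum ff'v$ in place $r$, and let $y'_r$ have $\sum f'fv$ in place $r$.

\begin{lem}\label{lem:action}
The operator $\Theta_{rs}$ kills each of these vectors whose indices include
neither $r$ nor $s$. For distinct $r,s,t$ we have
\begin{enumerate}
\item $\Theta_{rs}w_{rt}=a(w_{st}-w_{rt})$ and
  $\Theta_{rs}w_{tr}=a'(w_{ts}-w_{tr})$.
\item $\Theta_{rs}w_{rs}=-(a+a'+c)w_{rs}+ay_s+a'y'_r$.
\item $\Theta_{rs}y_r=-(a+a')y_r+a'w_{rs}+(a+c)w_{sr}+a'(y_s-y'_s)$.
\item $\Theta_{rs}y'_r=-(a+a')y'_r+(a'+c)w_{rs}+aw_{sr}+a(y'_s-y_s)$.
\end{enumerate}
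\end{lem}

\begin{proof}
The first claim and (a) follow from \eqref{eq:level1}. For the rest we may
take $n=2$ and $(r,s)=(1,2)$.

(b) We have $xfv=[x,f]v+(x,t_\lambda)fv$ for $x\in\lev$. So $\Omega_\lev$ acts
on $w_{12}$ by the scalar $(\lambda,\lambda)-a-a'-c$. By \eqref{eq:efv}, the
terms $e_\beta\otimes f_\beta$ contribute $ay_2$, and the terms
$f_\beta\otimes e_\beta$ contribute $a'y'_1$.

(c) On $y_1$ the operator $\Omega_\lev$ acts as $t_\lambda\otimes1$, that is,
by $(\lambda,\lambda)-a-a'$. The terms $f_\beta\otimes e_\beta$ act as zero.
If $\beta$ has level one then
\[
e_\beta ff'v=[[e_\beta,f],f']v+a(e_\beta,f)f'v+a'(e_\beta,f')fv.
\]
Tensor this with $f_\beta v$ and sum over $\beta$ and over the terms of $w$.
The last two summands give $aw_{21}+a'w_{12}$. Since
$[e_\beta,f]=\sum_\mu(e_\beta,[f,x^\mu])x_\mu$, the first gives
\[
-\sum\sum_\mu[x_\mu,f']v\otimes[x^\mu,f]v=c\,w_{21}.
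\]
If $\beta$ has level two then
$e_\beta ff'v=[e_\beta,f]f'v=a'(e_\beta,[f,f'])v$. These roots therefore
contribute $a'\sum v\otimes[f,f']v=a'(y_2-y'_2)$. Roots of higher level
contribute nothing.

(d) Exchange the roles of $f$ and $f'$ in (c).
\end{proof}

Let $M=M(a,a',c)$ be the vector space with a basis of symbols
$w_{rs},y_r,y'_r$. Define operators $\Theta_{rs}=\Theta_{sr}$ on $M$ by the
formulas of Lemma \ref{lem:action}. The obvious map
\[
\varphi:M\to V^{\otimes n}
\]
then commutes with every $\Theta_{rs}$. Let $\tau$ be the involution of $M$
that exchanges $w_{rs}$ with $w_{sr}$ and $y_r$ with $y'_r$.

\begin{prop}\label{prop:kernel}
Assume that $w$ is attracting. If $i\ne j$ then $\varphi$ is injective. If
$i=j$ then its kernel is the $(-\eta)$-eigenspace of $\tau$.
\end{prop}

\begin{proof}
Grade each tensor factor by level. The spans of $\{w_{rs},w_{sr}\}$ for
$r<s$, and of $\{y_r,y'_r\}$, lie in distinct homogeneous components of
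$V^{\otimes n}$. So we may treat them one at a time.

Suppose that $i\ne j$. Then $w_{rs},w_{sr}$ are independent, because
$U_iv\cap U_jv=0$. Their coefficients in Lemma \ref{lem:action}(c), (d) form
a matrix of determinant
\[
aa'-(a+c)(a'+c)=-c(a+a'+c)\ne0.
\]
Hence $y_r,y'_r$ are independent.

Suppose that $i=j$. In $V^{\otimes n}$ we have $w_{sr}=\eta w_{rs}\ne0$ and
$y'_r=\eta y_r$. By Lemma \ref{lem:action}(c), the coefficient of $w_{rs}$ in
$\Theta_{rs}y_r$ is $a+\eta(a+c)\ne0$. Hence $y_r\ne0$.
\end{proof}

\begin{rmk}\label{rmk:sl3}
The proof of Lemma \ref{lem:action} applies equally to a Verma module for
$\sll_3$ of any highest weight $\Lambda$, with $\lev=\h$ and
$w=f_{\alpha_1}\otimes f_{\alpha_2}$. In that case $\Omega_\lev w=-w$, and the
vectors $w_{rs},y_r,y'_r$ form a basis of the weight space
$n\Lambda-\alpha_1-\alpha_2$ of the $n$th tensor power. The formulas of the
lemma are homogeneous in $(a,a',c)$. So for $c\ne0$ the space $M$, with the
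operators $\Theta_{rs}/c$, is this weight space for
$(\Lambda,\alpha_1)=a/c$ and $(\Lambda,\alpha_2)=a'/c$.
\end{rmk}

\section{Twisted homology}\label{sec:homology}\noindent
Throughout this section and the next, $w$ is an attracting eigentensor and
$h\in\C\setminus\R$. For distinct $z_1,\dots,z_n\in\C$ put
\begin{gather*}
X=\{(u,u')\in\C^2: u\ne u'\text{ and }u,u'\notin\{z_1,\dots,z_n\}\},\\
\Phi=(u-u')^{-ch}\prod_{r=1}^n(u-z_r)^{-ah}(u'-z_r)^{-a'h}.
\end{gather*}
Let $\cL$ be the rank one local system on $X$ of constant multiples of
branches of $\Phi$. Its dual $\cL^\vee$ is defined in the same way by
$\Phi^{-1}$.

Let $\ov X$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ at the points
$(z_r,z_r)$ and $(\infty,\infty)$. Then $\ov X\setminus X$ is a normal
crossing divisor. Up to sign, the exponents of $\Phi$ along its components
are $h$ times
\[
a,\quad a',\quad c,\quad a+a'+c,\quad na+c,\quad na'+c,\quad na+na'+c.
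\]
These numbers are positive, so none of the exponents is an integer.

\begin{lem}\label{lem:pairing}
The natural map from $H_2(X;\cL)$ to locally finite homology
$H_2^{\mathrm{lf}}(X;\cL)$ is an isomorphism. Hence there is an intersection
pairing
\[
\bil{-}{-}:H_2^{\mathrm{lf}}(X;\cL)\times H_2^{\mathrm{lf}}(X;\cL^\vee)\to\C.
\]
Suppose that the closures in $\ov X$ of two locally finite cycles meet only
in finitely many points of $X$, and that they meet transversally there. Then
their pairing is the sum of the local intersection numbers.
\end{lem}

\begin{proof}
This is standard. Let $\iota:X\to\ov X$ be the inclusion. Since $\cL$ has
nontrivial monodromy about every boundary component, the K\"unneth formula
shows that $\iota_!\cL\to R\iota_*\cL$ is a quasi-isomorphism. The first
claim follows by Poincar\'e duality. A locally finite cycle with support $Z$
defines a class in
\[
H^2_Z(X;\cL)=H^2_{\ov Z}(\ov X;R\iota_*\cL)=H^2_{\ov Z}(\ov X;\iota_!\cL),
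\]
and similarly for $\cL^\vee$. The pairing is the cup product of two such
classes, and this is supported on the intersection of the two closures.
\end{proof}

From now on we identify $H_2$ with $H_2^{\mathrm{lf}}$. Consider the
$M$-valued rational function
\[
\psi=\sum_{r\ne s}\frac{w_{rs}}{(u-z_r)(u'-z_s)}
+\sum_r\left(\frac{y_r}{(u-u')(u'-z_r)}+\frac{y'_r}{(u'-u)(u-z_r)}\right).
\]
For $\Sigma\in H_2(X;\cL)$, represented by a compact cycle, put
\[
I(\Sigma)=\int_\Sigma\Phi\,\psi\;du\wedge du'\in M .
\]

\begin{lem}\label{lem:periods}
The map $I:H_2(X;\cL)\to M$ has the following properties.
\begin{enumerate}
\item If $\Sigma$ is carried along continuously as $z_1,\dots,z_n$ move, then
  $I(\Sigma)$ is an $M$-valued solution of \eqref{eq:KZ}.
\item $I$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Remark \ref{rmk:sl3}, this is the integral formula of Schechtman and
Varchenko \cite{SV} for $\sll_3$, in weight $n\Lambda-\alpha_1-\alpha_2$ and
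with coupling constant $ch$. Their integrand has a further factor, a power of
$\prod_{r<s}(z_r-z_s)$, which disappears on passing from $\Omega$ to $\Theta$.

(b) Since no exponent of $\Phi$ along $\ov X\setminus X$ is an integer, the
theorem of Esnault, Schechtman and Viehweg \cite{ESV} (see also \cite{STV})
applies. It says that the twisted de Rham cohomology of $X$ is computed by
the algebra generated by the forms $d\log(u-z_r)$, $d\log(u'-z_r)$ and
$d\log(u-u')$. The coordinates of $\psi\,du\wedge du'$ span the degree two
part of this algebra, in view of the identity
\[
\frac1{(u-z)(u'-z)}=\frac1{(u-u')(u'-z)}+\frac1{(u'-u)(u-z)}.
\]
Thus they span the dual space of $H_2(X;\cL)$.
\end{proof}

Now take $z_r=r\ii$. Let $N$ be a horizontal line disjoint from $P$, oriented
to the right. Choose a continuous branch of each $\arg(u-z_r)$ along $N$, and
use it to define
\[
\Phi_N=|u-u'|^{-ch}\prod_r(u-z_r)^{-ah}(u'-z_r)^{-a'h}\qquad(u\ne u'\in N).
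\]
Let $N^+$ and $N^-$ be the parts of $N\times N$ on which $u-u'$ is positive
and negative. With the product orientation and the coefficient
$\Phi_N^{-1}$, each is a locally finite cycle for $\cL^\vee$. We put
\[
[N]=N^++\eta N^-.
\]

\begin{prop}\label{prop:factor}
If $\varphi I(\Sigma)=0$ then $\bil{\Sigma}{[N]}=0$.
\end{prop}

\begin{proof}
If $i\ne j$ then $\Sigma=0$, by Proposition \ref{prop:kernel} and Lemma
\ref{lem:periods}(b). Suppose that $i=j$, so that $a=a'$. The map
$T(u,u')=(u',u)$ preserves $\cL$, $\cL^\vee$ and the intersection pairing.
We have $\psi\circ T=\tau\psi$, and $T$ changes the sign of $du\wedge du'$.
Thus $I(T\Sigma)=-\tau I(\Sigma)$. By Proposition \ref{prop:kernel} the right
hand side is $\eta I(\Sigma)$, and so $T\Sigma=\eta\Sigma$.

On the other hand, $T$ preserves $\Phi_N$ and reverses the orientation of
$N\times N$. Hence $TN^\pm=-N^\mp$ and $T[N]=-\eta[N]$. It follows that
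$\bil{\Sigma}{[N]}$ is equal to its own negative.
\end{proof}

\section{A criterion for faithfulness}\label{sec:criterion}\noindent
By an \emph{arc} we mean an oriented smooth embedded arc $F\subset\C$ whose
two endpoints lie in $P$ and whose interior $F^\circ$ avoids $P$. Let $F'$ be
a nearby parallel copy with the same endpoints, lying to the right of $F$.
The open square $F^\circ\times F'^\circ$ is closed in $X$. A branch of $\Phi$
on this square makes it a locally finite cycle $[F]$. Up to a nonzero scalar,
the class of $[F]$ depends only on the isotopy class of $F$.

We say that $F$ is \emph{taut} if it is transverse to $N$ and meets $N$ in as
few points as its isotopy class allows. We then also arrange that $F$ and
$F'$ are vertical near $N$. Let $x_1,\dots,x_d$ be the crossings, in order
along $F$, and let $x'_1,\dots,x'_d$ be the neighboring crossings of $F'$. For
the rest of this section, $i$ and $j$ index crossings. Put $\epsilon_i=1$ if
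$F$ points upward at $x_i$, and $\epsilon_i=-1$ otherwise.

Choose a continuous branch of $\sum_r\arg(u-z_r)$ on the thin strip bounded
by $F^\circ$ and $F'^\circ$. At both $x_i$ and $x'_i$ it exceeds the branch
chosen along $N$ by the same amount $2\pi m_i$, where $m_i\in\Z$. Choose also
a continuous branch of $\arg(u-u')$ on $F^\circ\times F'^\circ$, and let
$\pi b_{ij}$ be its value at $(x_i,x'_j)$. Then $b_{ij}\in\Z$. Finally, put
\[
E_{ij}=2am_i+2a'm_j+cb_{ij}.
\]
Other choices of branches only add constants to the arrays $m_i$, $b_{ij}$
and $E_{ij}$.

\begin{lem}\label{lem:formula}
Write $q^E=e^{\pi\ii hE}$. Up to a nonzero scalar,
\begin{equation}\label{eq:sum}
\bil{[F]}{[N]}=\sum_{i,j=1}^d\epsilon_i\epsilon_j\,\eta^{b_{ij}}\,q^{-E_{ij}}.
\end{equation}
\end{lem}

\begin{proof}
In $\mathbb P^1\times\mathbb P^1$ the closures of the two cycles meet only at
the points $(x_i,x'_j)$, all of which lie in $X$. So Lemma \ref{lem:pairing}
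applies. Up to an overall sign, the intersection at $(x_i,x'_j)$ has sign
$\epsilon_i\epsilon_j$. The point lies in $N^+$ or $N^-$ according as
$b_{ij}$ is even or odd. The value of $\Phi/\Phi_N$ there is $q^{-E_{ij}}$.
\end{proof}

The next result is the reason for asking that $c$ be positive.

\begin{thm}\label{thm:key}
Let $F$ be taut, and let $a,a',c$ be any positive real numbers. If $(i,j)$
minimizes $E_{ij}$ then
\[
b_{ii}=b_{ij}=b_{jj},\qquad m_i=m_j,\qquad\epsilon_i=\epsilon_j.
\]
\end{thm}

Its proof uses only plane topology, and is given in Appendix
\ref{sec:proof}. We now apply it.

\begin{thm}\label{thm:criterion}
Suppose that $(\g,\lambda)$ has an attracting eigentensor. If $\eta=-1$,
suppose also that $c/(2a)$ is a fraction with odd numerator. Then no
nontrivial element of $B_n$ acts as a scalar on $V_q(\lambda)^{\otimes n}$.
\end{thm}

\begin{proof}
We first claim that if $F$ is taut and $d>0$, then the sum \eqref{eq:sum} is
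nonzero for some $h\in\C\setminus\R$. Functions $h\mapsto q^{-E}$ with
distinct $E$ are linearly independent. So it is enough to show that the terms
with least $E_{ij}$ all have the same sign. If $\eta=1$ this is immediate
from Theorem \ref{thm:key}. Let $\eta=-1$, so that $a=a'$, and let $(i,j)$ and
$(k,l)$ be two minimizing pairs. Theorem \ref{thm:key} gives
$4am_i+cb_{ij}=4am_k+cb_{kl}$, that is,
\[
\frac{c}{2a}\,(b_{ij}-b_{kl})=2(m_k-m_i).
\]
As $c/(2a)$ has odd numerator, $b_{ij}-b_{kl}$ is even. This proves the claim.

Now suppose that $\rho(g)$ is a scalar. Since $B_n$ is torsion-free, we may
replace $g$ by a power and assume that it is pure. By Lemma \ref{lem:DK},
$\rho_h(g)$ is a scalar for all $h$. Let $N_s=\R+(s+\frac12)\ii$ for
$1\le s<n$. Then $F_r$ is disjoint from $N_s$ whenever $s\ne r$.

By Lemma \ref{lem:periods}(a), $\varphi I([F_r])$ is a solution of
\eqref{eq:KZ} with values in $V^{\otimes n}$. Continuing it around $g$ drags
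the cycle $[F_r]$ to a nonzero multiple of $[gF_r]$. Since the monodromy is a
scalar, there is a number $\mu$, depending on $h$, with
\[
\varphi I\big([gF_r]-\mu[F_r]\big)=0.
\]
Proposition \ref{prop:factor} now gives, for all $s\ne r$ and all
$h\in\C\setminus\R$,
\[
\bil{[gF_r]}{[N_s]}=\mu\bil{[F_r]}{[N_s]}=0.
\]
By the claim, $gF_r$ can be isotoped off each $N_s$ with $s\ne r$. These
lines are disjoint, so by removing innermost bigons \cite[\S1.2]{FM} we can
isotope it off all of them at once.

Only one component of the complement of these lines contains two points of
$P$, and in that component every arc is isotopic to $F_r$, up to orientation.
Hence $g\sigma_rg^{-1}=\sigma_r$ for all $r$. Thus $g$ is the $k$th power of
the full twist, for some $k\in\Z$, and
\[
\rho_h(g)=\exp\Big(2\pi\ii hk\sum_{r<s}\Theta_{rs}\Big).
\]
By Remark \ref{rmk:Burau}, this is a scalar for all $h$ only if $k=0$.
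\end{proof}

\begin{rmk}
(i) Suppose that $a=a'$. The $(-\eta)$-eigenspace of $T$ on $H_2(X;\cL)$ is
the homological Lawrence--Krammer--Bigelow representation, with the
parameters of \cite{Big01} specialized to $q^{-2a}$ and $-\eta q^{-c}$.

(ii) If we put $c=0$ and $\eta=1$ in \eqref{eq:sum}, it factors as
\[
\Big(\sum_i\epsilon_iq^{-2am_i}\Big)\Big(\sum_j\epsilon_jq^{-2a'm_j}\Big).
\]
This is the pairing for a tensor product of two Burau representations. It
can vanish for a taut arc with $d>0$, as in \cite{Big99}. So the hypothesis
$c>0$ cannot be weakened to $c\ge0$ in Theorem \ref{thm:key}.
\end{rmk}

\section{Example}\label{sec:example}\noindent
Before treating all weights, we compare the first two fundamental
representations of $\g=\sll_4$.

Let $\lambda=\omega_2$, so that $V=\wedge^2\C^4$ and $a=1$. Then $\lev$
consists of the traceless elements of $\gl_2\oplus\gl_2$, and $U=U_2$ is the
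space of $2\times2$ matrices. On $U\otimes U$ we have
$\Omega_\lev=\tau_1+\tau_2$, where $\tau_1$ exchanges the two row indices and
$\tau_2$ exchanges the two column indices. Let $w$ span the line on which
$\tau_1=\tau_2=-1$. It is symmetric, because $\tau_1\tau_2$ exchanges the
tensor factors. It has $c=2$. So Theorem \ref{thm:criterion} applies.

For instance, let $F$ cross $N$ upward, turn clockwise about one point of
$P$, and cross back. With suitable branches,
\[
m_1=1,\quad m_2=0,\qquad b_{11}=b_{12}=1,\quad b_{21}=b_{22}=0.
\]
The pair $(2,2)$ is the only minimizer, and \eqref{eq:sum} equals
$(1-q^{-2})(1-q^{-4})$.

Now let $\lambda=\omega_1$, so that $V=\C^4$. Here $U=U_1$ has dimension $3$,
and $\Omega_\lev$ acts on $U\otimes U$ as $1$ plus the exchange of factors.
Thus $c$ is $-2$ or $0$, and there is no attracting eigentensor. The same
happens for every multiple of $\omega_1$ or $\omega_\ell$ in type
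$\mathsf A_\ell$.

\section{The main result}\label{sec:main}\noindent
It remains to find attracting eigentensors. Neither the sign of $c$ nor the
ratio $c/(2a)$ changes when the invariant form is multiplied by a positive
number, so we may normalize the form as convenient.

\begin{lem}\label{lem:roots}
Suppose that $\beta,\gamma$ are roots of level one, that $(\beta,\gamma)<0$,
and that $\beta-\gamma$ is not a root. Then there is an attracting
eigentensor with $\eta=1$.
\end{lem}

\begin{proof}
A compact real form of $\g$ gives a positive definite Hermitian form for
which the root spaces are orthogonal and $\Omega_\lev$ is self-adjoint. We
have
\[
\Omega_\lev(f_\beta\otimes f_\gamma)=(\beta,\gamma)\,f_\beta\otimes f_\gamma
+\cdots,
\]
where the omitted terms are multiples of
$f_{\beta+\delta}\otimes f_{\gamma-\delta}$ for roots $\delta$ of $\lev$.
None of them involves $f_\beta\otimes f_\gamma$ or $f_\gamma\otimes f_\beta$.

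If $f_\beta\in U_i$ and $f_\gamma\in U_j$ with $i\ne j$, consider the vector
$f_\beta\otimes f_\gamma$ of $U_i\otimes U_j$. If both lie in $U_i$, consider
the vector $f_\beta\otimes f_\gamma+f_\gamma\otimes f_\beta$ of the symmetric
square of $U_i$. In either case the Rayleigh quotient of $\Omega_\lev$ is
$(\beta,\gamma)<0$. So $\Omega_\lev$ has a negative eigenvalue on the space
in question.
\end{proof}

\begin{lem}\label{lem:orthogonal}
Let $S=\{i\}$. Suppose that $i$ lies in a Dynkin subdiagram of type $\so_m$,
$m\ge5$, as the node of the vector representation. Then there is an
attracting eigentensor with $\eta=1$.
\end{lem}

\begin{proof}
First let $\g=\so_m$, and take the usual coordinates $\varepsilon_j$ to be
orthonormal. Then $\lev=\C\oplus\so_{m-2}$ and $U_i=\C^{m-2}$. Let $w$ be the
$\so_{m-2}$-invariant symmetric tensor. The summand $\C$ of $\lev$ contributes
$(\varepsilon_1,\varepsilon_1)=1$ to the eigenvalue of $\Omega_\lev$ on $w$.
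The summand $\so_{m-2}$ contributes minus the value of its Casimir element on
$U_i$, which is $m-3$. Hence $c=m-4>0$.

In general, take the same $w$ inside the subalgebra given by the subdiagram.
Let $\delta$ be a positive root of $\lev$ not supported on the subdiagram,
and let $f_\beta$ occur in $w$. Then $\delta-\beta$ has coefficients of both
signs, so $[e_\delta,f_\beta]=0$. Hence the additional terms of $\Omega_\lev$
kill $w$, and $w$ is still an attracting eigentensor.
\end{proof}

Note that Lemma \ref{lem:orthogonal} includes the long node of $\mathsf B_2$
($m=5$) and the middle node of $\mathsf A_3$ ($m=6$).

\begin{defn}
The pair $(\g,\lambda)$ is \emph{exceptional} if, for some $k\ge1$, one of
the following holds:
\begin{enumerate}
\item $\g$ has type $\mathsf A_\ell$, and $\lambda=k\omega_1$ or
  $\lambda=k\omega_\ell$.
\item $\g$ has type $\mathsf C_\ell$, $\lambda=k\omega_1$, and the numerator
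  of $(\ell-1)/k$ in lowest terms is even.
\item $\g$ has type $\mathsf G_2$, $\lambda=k\omega_1$, and $k$ is odd.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:main}
Let $\g$ be a simple Lie algebra and $\lambda\ne0$ a dominant integral weight
such that $(\g,\lambda)$ is not exceptional. For every $n\ge2$, the braid
group $B_n$ acts faithfully on $V_q(\lambda)^{\otimes n}$. Moreover, no
nontrivial braid acts as a scalar.
\end{thm}

\begin{proof}
We check the hypothesis of Theorem \ref{thm:criterion}.

Suppose that $|S|\ge2$. Choose distinct $i,j\in S$ so that the path joining
them in the Dynkin diagram contains no other node of $S$. Let
$\beta=\alpha_i$, and let $\gamma$ be the sum of the remaining simple roots
on the path. Then $\gamma$ is a root of level one and $(\beta,\gamma)<0$.
The difference $\beta-\gamma$ has coefficients of both signs. So Lemma
\ref{lem:roots} applies.

From now on $\lambda=k\omega_i$. Suppose that $i$ has two neighbors $j,l$,
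joined to it by bonds of multiplicities $n_j,n_l$. If $n_j=n_l=1$, then $i$
is the middle node of a subdiagram $\mathsf A_3$, and Lemma
\ref{lem:orthogonal} applies. Otherwise let $\beta,\gamma$ be the images of
$\alpha_i$ under the simple reflections at $j,l$. Since
$(\alpha_j,\alpha_l)=0$, we have
\[
(\beta,\gamma)=(\alpha_i,\alpha_i)\Big(1-\frac{n_j+n_l}{2}\Big)<0.
\]
Again $\beta-\gamma$ has coefficients of both signs, and Lemma
\ref{lem:roots} applies.

We are left with the end nodes of diagrams not of type $\mathsf A$.

Lemma \ref{lem:orthogonal} covers node $1$ of $\mathsf B_\ell$, node $\ell$
of $\mathsf C_\ell$ (through $\mathsf B_2$), and node $1$ of $\mathsf F_4$
(through $\mathsf B_3$). It also covers every end node in types $\mathsf D$
and $\mathsf E$: take the path from that node to the branch node, together
with the other two neighbors of the branch node.

Lemma \ref{lem:roots} covers node $4$ of $\mathsf F_4$, with
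\[
\beta=\tfrac12(\varepsilon_1-\varepsilon_2-\varepsilon_3-\varepsilon_4),\qquad
\gamma=\tfrac12(\varepsilon_1+\varepsilon_2+\varepsilon_3+\varepsilon_4).
\]
It also covers node $2$ of $\mathsf G_2$, with $\beta=\alpha_2$ and
$\gamma=3\alpha_1+\alpha_2$.

In the three remaining cases we use antisymmetric eigentensors.

For node $\ell$ of $\mathsf B_\ell$, take the $\varepsilon_j$ orthonormal.
Then $\lev=\gl_\ell$, the module $U_\ell$ is the dual of its natural module,
and $\Omega_\lev$ exchanges the factors of $U_\ell\otimes U_\ell$. Any nonzero
antisymmetric tensor has $c=1$. Here $a=k/2$, so $c/(2a)=1/k$.

For node $1$ of $\mathsf C_\ell$, again take the $\varepsilon_j$ orthonormal.
Then $\lev=\C\oplus\mathfrak{sp}_{2\ell-2}$ and $U_1=\C^{2\ell-2}$. The
Casimir element of $\mathfrak{sp}_{2\ell-2}$ acts on $U_1$ by $2\ell-1$. As
in Lemma \ref{lem:orthogonal}, the invariant antisymmetric tensor has
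$c=2\ell-2$. Here $a=k$, so $c/(2a)=(\ell-1)/k$.

For node $1$ of $\mathsf G_2$, take $(\alpha_1,\alpha_1)=2$ and
$(\alpha_2,\alpha_2)=6$. The module $U_1$ has basis
$f_{\alpha_1},f_{\alpha_1+\alpha_2}$. On its symmetric square, which is
irreducible, $\Omega_\lev$ acts by $(\alpha_1,\alpha_1)=2$. The trace of
$\Omega_\lev$ on the two-dimensional weight space of $U_1\otimes U_1$ is
$2(\alpha_1,\alpha_1+\alpha_2)=-2$. So the antisymmetric tensor has $c=4$.
Here $a=k$, so $c/(2a)=2/k$.

In each of these three cases $c>0$, and $c/(2a)$ has odd numerator unless
$(\g,\lambda)$ is exceptional.
\end{proof}

\begin{rmk}
(i) The matrices of $\rho$ can be written with entries that are rational
functions over $\mathbb Q$ in a root of $q$. So Theorem \ref{thm:main} also
holds when $q$ is any transcendental complex number.

(ii) The braiding is natural. Hence $B_n$ acts faithfully on $W^{\otimes n}$
for every finite-dimensional $U_q(\g)$-module $W$ of type 1 that has a
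summand $V_q(\lambda)$ as in the theorem.
\end{rmk}

\section{Hecke algebras and link invariants}\noindent
Let $H_m(q)$ be the Iwahori--Hecke algebra over $\Z[q,q^{-1}]$, the quotient
of the group algebra of $B_m$ by the relations
$(\sigma_r-q)(\sigma_r+q^{-1})=0$. Replacing each strand by two parallel
strands defines a homomorphism
\[
B_n\to B_{2n},\qquad
\sigma_r\mapsto\sigma_{2r}\sigma_{2r-1}\sigma_{2r+1}\sigma_{2r}.
\]

\begin{cor}\label{cor:Hecke}
For every $n\ge2$, the composite $B_n\to B_{2n}\to H_{2n}(q)^\times$ is
injective.
\end{cor}

\begin{proof}
Let $W=V_q(\omega_1)$ for $\sll_4$. After $\check R$ is multiplied by a
scalar, the action of $B_{2n}$ on $W^{\otimes2n}$ factors through $H_{2n}(q)$
\cite{Jim}. So a braid in the kernel acts as a scalar on
$(W\otimes W)^{\otimes n}$. By naturality it acts as a scalar on the summand
$V_q(\omega_2)^{\otimes n}$. It is therefore trivial, by Theorem
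\ref{thm:main}.
\end{proof}

Let $J_\lambda$ be the Reshetikhin--Turaev invariant of oriented links all of
whose components are colored by $V_q(\lambda)$.

\begin{cor}\label{cor:links}
Let $(\g,\lambda)$ be as in Theorem \ref{thm:main}, and let $g\in B_n$. If
$J_\lambda$ takes the same value on the closure $\hat g$ as on the unlink
with $n$ components, then $g=1$.
\end{cor}

\begin{proof}
Write $V_q(\lambda)^{\otimes n}=\bigoplus_\nu V_q(\nu)\otimes K_\nu$, where
$B_n$ acts on the multiplicity spaces $K_\nu$. Then
\[
J_\lambda(\hat g)=\vartheta^{-1}\sum_\nu\dim_qV_q(\nu)\,\tr(g|K_\nu),
\]
where the framing factor $\vartheta$ is a power of $q$. The value on the
unlink is $\sum_\nu\dim_qV_q(\nu)\dim K_\nu$.

Specialize $q$ to $e^{\pi\ii/p}$, where $p$ is a large multiple of $6$. The
quantum dimensions are then positive and, by \cite{Wen}, the representations
$K_\nu$ are unitary. Equality of the two values forces $g$ to act as
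$\vartheta$ on every $K_\nu$. This holds for infinitely many $p$, so
$\rho(g)$ is a scalar. Now apply Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{Proof of Theorem \ref{thm:key}}\label{sec:proof}\noindent
We keep the notation for taut arcs from Section \ref{sec:criterion}. No Lie
theory is used here.

Let $\gamma$ parametrize $F$ by arc length, with $\gamma(s_i)=x_i$. We
parametrize $F'$ by
\[
\gamma_1(s)=\gamma(s)-\ii\,\delta(s)\,\dot\gamma(s).
\]
Here $\delta$ is a small positive multiple of a fixed smooth function which
vanishes at the two ends, is positive elsewhere, and is constant near
$[s_1,s_d]$.

The quotient $D(s,s')=(\gamma(s)-\gamma(s'))/(s-s')$, extended by
$D(s,s)=\dot\gamma(s)$, is continuous and nowhere zero. Let $\theta(s,s')$ be
a continuous branch of its argument. It is symmetric in $s$ and $s'$, because
$D$ is. Put $\theta_{ij}=\theta(s_i,s_j)/\pi$. This is an integer if
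$i\ne j$, and lies in $\frac12+\Z$ if $i=j$. (Numbers of this kind also
appear, as zero numbers and Morse indices, in the work of Fiedler and Rocha
\cite{FR} on parabolic equations.)

\begin{lem}\label{lem:secant}
For a suitable branch of $\arg(u-u')$ we have
\[
b_{ij}=
\begin{cases}
\theta_{ij} & \text{if } i>j\\
\theta_{ii}+\frac12 & \text{if } i=j\\
\theta_{ij}+1 & \text{if } i<j.
\end{cases}
\]
Moreover, $\epsilon_i=-(-1)^{b_{ii}}$.
\end{lem}

\begin{proof}
We have
\[
\gamma(s)-\gamma_1(s')=D(s,s')
\Big(s-s'+\ii\,\delta(s')\frac{\dot\gamma(s')}{D(s,s')}\Big).
\]
On a neighborhood of the diagonal, independent of $\delta$, the second factor
lies in the upper half plane. Outside that neighborhood it is close to the
real number $s-s'$. So it has a continuous argument with values in
$(-\pi/2,3\pi/2)$. This argument is $\pi/2$ if $s=s'$. As $\delta$ shrinks,
it tends to $0$ if $s>s'$ and to $\pi$ if $s<s'$. The formula follows, since
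both sides are integers.

Finally, $F$ points upward at $x_i$ exactly when $x_i-x'_i<0$, that is, when
$b_{ii}$ is odd.
\end{proof}

For crossings $i\ne l$, let $\Gamma_{il}$ be the loop that follows $F$ from
$x_i$ to $x_l$ and returns along $N$. Writing $\wind$ for the winding number,
the definition of $m_i$ gives
\begin{equation}\label{eq:wind}
m_l-m_i=\sum_{p\in P}\wind(\Gamma_{il},p).
\end{equation}

\begin{lem}\label{lem:loop}
Suppose that $\theta_{ij}<\theta_{ii}$ for some $j$. Then there is a crossing
$l\ne i$ such that:
\begin{enumerate}
\item $\wind(\Gamma_{il},p)\le0$ for every point $p\in\C$ not on $\Gamma_{il}$.
\item $m_l<m_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $j\ne i$ and $\theta_{ij}\le\theta_{ii}-\frac12$. Move $s$ from
$s_i$ toward $s_j$, and stop when $\theta(s_i,s)$ first takes the value
$\theta_0=\pi(\theta_{ii}-\frac12)$. Since $\theta_0\in\pi\Z$, the point
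$\gamma(s)$ then lies on $N$. So we stop at $s=s_l$ for some $l\ne i$.

For $s\ne s_i$ between $s_i$ and $s_l$, put
\[
\zeta(s)=\log|\gamma(s)-x_i|+\ii\,\theta(s_i,s).
\]
Then $\gamma(s)=G(\zeta(s))$, where $G(\xi)=x_i\pm e^\xi$ and the sign is
that of $s_j-s_i$. The path $\zeta$ is simple, because $\gamma$ is. It begins
as a horizontal ray coming from the left, because $F$ is straight near $x_i$.
It stays above the line $\operatorname{Im}\xi=\theta_0$ until it reaches that
line at $\zeta(s_l)$.

Follow $\zeta$, and then go left along this line. The resulting simple path
bounds a region $R$, which is the union of a bounded set and a horizontal
half strip. The region lies to the right of the path, so its boundary is
traversed clockwise. The holomorphic map $G$ takes this boundary to
$\Gamma_{il}$, and tends to $x_i$ at the far end of the half strip. By the
argument principle,
\begin{equation}\label{eq:count}
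\wind(\Gamma_{il},p)=-\#\{\xi\in R:G(\xi)=p\}\le0.
\end{equation}

(b) By \eqref{eq:wind} and \eqref{eq:count} we have $m_l\le m_i$, with
equality only if $G(R)$ misses $P$. In that case $G$, extended over the point
at infinity of $R$, contracts $\Gamma_{il}$ in $\C\setminus P$. A lift of $F$
and a lift of $N$ to the universal cover then meet twice. So $F$ and $N$
bound a bigon in $\C\setminus P$ \cite[Lemma~1.8 and \S1.2.7]{FM}. Pushing
$F$ across the bigon removes two crossings, which contradicts tautness.
\end{proof}

\begin{lem}\label{lem:descent}
Let $i,j$ be crossings.
\begin{enumerate}
\item If $b_{ij}<b_{ii}$, there is a crossing $l$ with $m_l<m_i$ and
  $b_{lj}\le b_{ij}$.
\item If $b_{ij}<b_{jj}$, there is a crossing $l$ with $m_l<m_j$ and
  $b_{il}\le b_{ij}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemma \ref{lem:secant},
\[
\theta_{ij}\le b_{ij}\le b_{ii}-1<\theta_{ii}.
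\]
Take $l$ as in Lemma \ref{lem:loop}, so that $m_l<m_i$. As $u$ runs along $F$
from $x_i$ to $x_l$, the argument of $u-x'_j$ increases by
$\pi(b_{lj}-b_{ij})$.

Let $p^\pm=x'_j\pm\ii\varepsilon$, with $\varepsilon>0$ small. These two
points are mirror images in $N$. So the changes in $\arg(u-p^+)$ and
$\arg(u-p^-)$ along the part of $\Gamma_{il}$ in $N$ cancel each other. Along
the part in $F$, each change tends to $\pi(b_{lj}-b_{ij})$ as
$\varepsilon\to0$. Therefore, for small $\varepsilon$,
\[
b_{lj}-b_{ij}=\wind(\Gamma_{il},p^+)+\wind(\Gamma_{il},p^-).
\]
This is at most zero by Lemma \ref{lem:loop}(a).

(b) The arc $F'$ is also taut, and has the same numbers $m_i$. Being
$C^1$-close to $F$, it has the same numbers $\theta_{ij}$. Now
\[
\theta_{ji}=\theta_{ij}\le b_{ij}\le b_{jj}-1<\theta_{jj}.
\]
Apply Lemma \ref{lem:loop} to $F'$ at the crossing $j$. We obtain $l$ with
$m_l<m_j$, and a loop with no positive winding numbers. As $u'$ runs along
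$F'$ from $x'_j$ to $x'_l$, the argument of $u'-x_i$ increases by
$\pi(b_{il}-b_{ij})$. Conclude as in (a), with $p^\pm=x_i\pm\ii\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $(i,j)$ minimize $E_{ij}$. If $b_{ij}<b_{ii}$, then Lemma
\ref{lem:descent}(a) gives $l$ with $E_{lj}<E_{ij}$, because $a$ and $c$ are
positive. Hence $b_{ij}\ge b_{ii}$. In the same way, Lemma
\ref{lem:descent}(b) shows that $b_{ij}\ge b_{jj}$.

From the definition of $E$ we have the identity
\[
a(E_{ij}-E_{ii})+a'(E_{ij}-E_{jj})
=c\big(a(b_{ij}-b_{ii})+a'(b_{ij}-b_{jj})\big).
\]
The two differences on the left are at most zero, by minimality. The two on
the right are at least zero. So all four vanish. Thus $b_{ii}=b_{ij}=b_{jj}$
and $E_{ii}=E_{jj}$, and it follows that $m_i=m_j$. Finally,
$\epsilon_i=\epsilon_j$ by Lemma \ref{lem:secant}.
\end{proof}

\begin{thebibliography}{Big02}

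\bibitem[BBB]{BBB} V.~Bharathram, J.~S.~Birman, and T.~E.~Brendle,
\emph{The Burau representation of the braid group is faithful for $n=4$},
preprint (2026), arXiv:2607.05283.

\bibitem[Big99]{Big99} S.~Bigelow, \emph{The Burau representation is not
faithful for $n=5$}, Geom. Topol. \textbf{3} (1999), 397--404.

\bibitem[Big01]{Big01} S.~Bigelow, \emph{Braid groups are linear},
J. Amer. Math. Soc. \textbf{14} (2001), 471--486.

\bibitem[Big02]{Big02} S.~Bigelow, \emph{Does the Jones polynomial detect the
unknot?}, J. Knot Theory Ramifications \textbf{11} (2002), 493--505.

\bibitem[Bou]{Bou} N.~Bourbaki, \emph{Lie groups and Lie algebras, Chapters
4--6}, Springer, 2002.

\bibitem[DG]{DG} S.~Doty and A.~Giaquinto, \emph{Schur--Weyl duality for
tensor powers of the Burau representation}, Res. Math. Sci. \textbf{8} (2021).

\bibitem[Dri]{Dri} V.~G.~Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad
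Math. J. \textbf{1} (1990), 1419--1457.

\bibitem[ESV]{ESV} H.~Esnault, V.~Schechtman, and E.~Viehweg,
\emph{Cohomology of local systems on the complement of hyperplanes},
Invent. Math. \textbf{109} (1992), 557--561; erratum, \textbf{112} (1993), 447.

\bibitem[FM]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class
groups}, Princeton University Press, 2012.

\bibitem[FR]{FR} B.~Fiedler and C.~Rocha, \emph{Heteroclinic orbits of
semilinear parabolic equations}, J. Differential Equations \textbf{125}
(1996), 239--281.

\bibitem[Ito]{Ito} T.~Ito, \emph{A kernel of a braid group representation
yields a knot with trivial knot polynomials}, Proc. Amer. Math. Soc.
\textbf{143} (2015).

\bibitem[JK]{JK} C.~Jackson and T.~Kerler, \emph{The
Lawrence--Krammer--Bigelow representations of the braid groups via
$U_q(\mathfrak{sl}_2)$}, Adv. Math. \textbf{228} (2011), 1689--1717.

\bibitem[Jim]{Jim} M.~Jimbo, \emph{A $q$-analogue of
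$U(\mathfrak{gl}(N+1))$, Hecke algebra, and the Yang--Baxter equation},
Lett. Math. Phys. \textbf{11} (1986), 247--252.

\bibitem[Jon]{Jon} V.~F.~R.~Jones, \emph{Hecke algebra representations of
braid groups and link polynomials}, Ann. of Math. (2) \textbf{126} (1987),
335--388.

\bibitem[Kas]{Kas} C.~Kassel, \emph{Quantum groups}, Graduate Texts in
Mathematics 155, Springer, 1995.

\bibitem[KT]{KT} C.~Kassel and V.~Turaev, \emph{Braid groups}, Graduate Texts
in Mathematics 247, Springer, 2008.

\bibitem[Koh]{Koh} T.~Kohno, \emph{Monodromy representations of braid groups
and Yang--Baxter equations}, Ann. Inst. Fourier \textbf{37} (1987), 139--160.

\bibitem[Kra]{Kra} D.~Krammer, \emph{Braid groups are linear}, Ann. of Math.
(2) \textbf{155} (2002), 131--156.

\bibitem[Law]{Law} R.~J.~Lawrence, \emph{Homological representations of the
Hecke algebra}, Comm. Math. Phys. \textbf{135} (1990), 141--191.

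\bibitem[LP]{LP} D.~D.~Long and M.~Paton, \emph{The Burau representation is
not faithful for $n\ge6$}, Topology \textbf{32} (1993), 439--447.

\bibitem[MW]{MW} I.~Marin and E.~Wagner, \emph{A cubic defining algebra for
the Links--Gould polynomial}, Adv. Math. \textbf{248} (2013), 1332--1365.

\bibitem[Moo]{Moo} J.~A.~Moody, \emph{The Burau representation of the braid
group $B_n$ is unfaithful for large $n$}, Bull. Amer. Math. Soc. \textbf{25}
(1991), 379--384.

\bibitem[RT]{RT} N.~Yu.~Reshetikhin and V.~G.~Turaev, \emph{Ribbon graphs and
their invariants derived from quantum groups}, Comm. Math. Phys. \textbf{127}
(1990), 1--26.

\bibitem[STV]{STV} V.~Schechtman, H.~Terao, and A.~Varchenko, \emph{Local
systems over complements of hyperplanes and the Kac--Kazhdan conditions for
singular vectors}, J. Pure Appl. Algebra \textbf{100} (1995), 93--102.

\bibitem[SV]{SV} V.~Schechtman and A.~Varchenko, \emph{Arrangements of
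hyperplanes and Lie algebra homology}, Invent. Math. \textbf{106} (1991),
139--194.

\bibitem[Wen]{Wen} H.~Wenzl, \emph{$C^*$ tensor categories from quantum
groups}, J. Amer. Math. Soc. \textbf{11} (1998), 261--282.

\bibitem[Zin]{Zin} M.~G.~Zinno, \emph{On Krammer's representation of the
braid group}, Math. Ann. \textbf{321} (2001), 197--211.

\end{thebibliography}

\end{document}
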